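\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\DeclareMathOperator{\im}{Im}
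\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Hyperbolic sine-Gordon at and beyond $4\pi$]{Gibbs dynamics for the hyperbolic sine-Gordon equation at and beyond $\beta^2=4\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global dynamics for the renormalised sine-Gordon wave equation on the two-dimensional torus, Hamiltonian or stochastically damped, and prove that the Gibbs measure is invariant. The result holds for all $\beta^2\le 4\pi(1+\eps)$, where $\eps>0$ is a small absolute constant. It thus enters the regime $\beta^2\ge4\pi$, where the Gibbs measure is singular with respect to the free field. The range obtained by Zine [Hyperbolic sine-Gordon model beyond the first threshold] ends near $2.046\pi$. Following an idea of Bourgain--Bulut and Sun--Tzvetkov--Xu, we derive $L^\infty$ bounds on the truncated solutions from invariance, at the cost of a small power of the truncation parameter. These bounds allow us to compare the truncations at frequencies $N$ and $N^2$.
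\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The hyperbolic sine-Gordon model}

This article is concerned with the limit $N\to\infty$ of the equations
\begin{equation}\label{eq:SG}
\partial_t^2u_N+\varkappa\,\partial_tu_N+(1-\Delta)u_N+\lambda\gamma_N\Pi_N\sin(\beta\Pi_Nu_N)=\sqrt{2\varkappa}\,\xi
\end{equation}
on $\R_+\times\T^2$, where $\T=\R/2\pi\Z$, $\beta>0$, $\lambda\in\R$, and $\xi$ is a space-time white noise with law $\PP$. We treat both the Hamiltonian case $\varkappa=0$ and the damped case $\varkappa=1$. The multiplier $\Pi_N$ has symbol $\chi(n/N)$, where $\chi$ is smooth, radial and non-increasing, equals $1$ on the ball of radius $\frac12$, and vanishes outside the unit ball.

Let $\mu$ be the Gaussian measure with covariance $(1-\Delta)^{-1}$, and let $\mu'$ be the white noise on $\T^2$. The renormalisation constant is
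\[
\gamma_N=\exp\Big(\frac{\beta^2}{2}\E^\mu|\Pi_Nu(0)|^2\Big)\sim N^{\alpha},\qquad \alpha:=\frac{\beta^2}{4\pi}.
\]
Fix $s>0$ and put $\cH^{-s}=H^{-s}\times H^{-s-1}$. For each $N$ the nonlinearity is globally Lipschitz, so \eqref{eq:SG} has a global flow $\Phi^N_t(\vec u_0,\xi)=(u_N,\partial_tu_N)(t)$ on $\cH^{-s}$. The equation splits into a linear part and a finite-dimensional Hamiltonian or Langevin system. It therefore preserves $\vec\nu_N=\nu_N\otimes\mu'$, where
\[
\nu_N({\rm d}u)=\frac1{Z_N}e^{-V_N(u)}\mu({\rm d}u),\qquad V_N(u)=-\frac{\lambda\gamma_N}{\beta}\int_{\T^2}\cos(\beta\Pi_Nu)\,{\rm d}x.
\]
In the range of $\beta$ considered here, $\nu_N$ has a weak limit $\nu=\nu_\infty$, the sine-Gordon measure (Theorem~\ref{th:measure}). We write $\vec\nu=\nu\otimes\mu'$ and $\vec\mu=\mu\otimes\mu'$.

The nature of the problem changes at $\beta^2=4\pi$. From this value on, the variance of $\gamma_N\int\sin(\beta\Pi_Nu)\,{\rm d}x$ under $\mu$ diverges, so the nonlinearity has to be averaged in time. Moreover $\nu$ becomes singular with respect to $\mu$, so an almost sure result for Gaussian data says nothing about Gibbs data.

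\subsection{Wave dynamics}

Our main result crosses this threshold.

\begin{thm}\label{th:main}
There is an absolute constant $\eps>0$ with the following property. Let $0<\beta^2\le4\pi(1+\eps)$, $\lambda\in\R$ and $\varkappa\in\{0,1\}$. Then there is a measurable map $(\vec u_0,\xi)\mapsto\Phi(\vec u_0,\xi)\in C(\R_+;\cH^{-s})$, defined $\vec\nu\otimes\PP$-almost everywhere, such that:
\begin{enumerate}
\item For almost every $(\vec u_0,\xi)$ there is $\tau>0$ such that $\Phi_t^N(\vec u_0,\xi)-\Phi_t(\vec u_0,\xi)\to0$ in $L^2\times H^{-1}$, uniformly for $t\in[0,\tau]$.
\item Let $(\vec u_{0,N})_N$ be any sequence, independent of $\xi$, such that $\vec u_{0,N}$ has law $\vec\nu_N$ and converges to $\vec u_0$ in probability in $\cH^{-s}$. Then, for every $T>0$,
\[
\Phi^N(\vec u_{0,N},\xi)\to\Phi(\vec u_0,\xi)\quad\text{in probability in }C([0,T];\cH^{-s}).
\]
\item For all $t,r\ge0$, the law of $\Phi_t$ under $\vec\nu\otimes\PP$ is $\vec\nu$, and almost surely $\Phi_{r+t}(\vec u_0,\xi)=\Phi_t\big(\Phi_r(\vec u_0,\xi),\xi(r+\cdot)\big)$.
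\end{enumerate}
\end{thm}

\begin{rmk}
The constant $\eps$ given by the proof is very small. In particular we do not reach $\beta^2=6\pi$, which Zine \cite{Zine} identified as a critical value for this equation. In (2) each truncated equation starts from its own Gibbs measure, as in \cite{ORSW}; such sequences exist by Skorokhod's theorem. With one and the same datum for all $N$, we only claim the local statement (1).
\end{rmk}

\subsection{The Gibbs measures}

Although $\nu$ may be singular, its marginal on frequencies below $L$ charges very little the sets whose Gaussian measure is much smaller than $\exp(-CL^{3\eps})$. This is how we pass between Gaussian and Gibbs data.

\begin{thm}\label{th:measure}
Let $0<\eps\le\frac16$ and $\alpha\le1+\eps$. Then $\nu_N$ converges weakly on $H^{-s}$ to a measure $\nu$. If $A$ depends only on the Fourier modes $|n|\le L$, with $L\ge1$, then
\begin{equation}\label{eq:marginal}
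\nu_J(A)\le e^{CL^{3\eps}}\mu(A)^{1/2}\qquad\text{for all }J\le\infty.
\end{equation}
For finite $J$ we also have
\begin{equation}\label{eq:density}
\int\Big(\frac{{\rm d}\nu_J}{{\rm d}\mu}\Big)^{\pm2}{\rm d}\mu\le e^{CJ^{3\eps}}.
\end{equation}
If $\alpha\ge1$ and $\lambda\ne0$, then $\nu$ and $\mu$ are mutually singular.
\end{thm}

\begin{rmk}
With other regularisations, the existence of the sine-Gordon measure and its singularity are known in a larger range; see \cite{BK,BaBo,GM}. We include a short proof, based on the Polchinski equation as in \cite{BK,BaBo}, because we need \eqref{eq:marginal} for the cutoff $\Pi_N$.
\end{rmk}

\subsection{Comparison with the parabolic equation and other wave models}

The parabolic sine-Gordon equation was solved locally by Hairer--Shen \cite{HS} for $\beta^2<\frac{16\pi}3$, and by Chandra--Hairer--Shen \cite{CHS} for $\beta^2<8\pi$. There a first order expansion suffices below $4\pi$, and regularity structures are used from $4\pi$ on. Both arguments rest on Schauder estimates in $L^\infty$, which fail for the wave equation.

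For \eqref{eq:SG}, Oh--Robert--Sosoe--Wang \cite{ORSW} constructed the Gibbs dynamics when $\beta^2<2\pi$ and asked about larger values. Zine \cite{Zine} reached $\beta^2<2\pi\big(1+\frac{3\sqrt{241}-41}{122}\big)\approx2.046\pi$ in the damped case. He found that the imaginary chaos gains half a derivative near the light cone, and that modulation weights are cheap in products. Both observations are used below. An $L^\infty$-based theory for the sinh-Gordon equation is developed in \cite{FZ}. For wave equations with cubic nonlinearities, singular Gibbs measures were shown to be invariant in \cite{Br,BDNY}.

Our starting point is the argument by which Sun--Tzvetkov--Xu \cite{STX}, building on Bourgain--Bulut \cite{BB}, prove weak universality for fractional wave equations. They have no Cauchy theory for the truncated equations which is uniform in $N$. Instead, invariance bounds the solutions in $L^\infty$ up to a small power of $N$, and this loss is absorbed by a negative power of $N$ in a comparison estimate. We add three ingredients.

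First, a variation of constants formula turns invariance into a \emph{space-time} estimate, which sees the gain near the cone (Lemma~\ref{le:invariance}). Second, all exceptional sets have Gaussian measure at most $\exp(-N^{7\eps})$, so they remain negligible for the singular measure. Third, as there is no limiting solution to compare with, we compare the truncations $N$ and $N^2$, and propagate a small polynomial bound on the inverse of the linearised operator. After the high frequencies are eliminated, the two equations differ by a small error and by a divergent local term. The local term cancels between opposite charges, as it does in \cite{HS}. The reduction, and the use of rapidly growing scales, are modelled on the Lyapunov--Schmidt and Nash--Moser schemes for Hamiltonian equations \cite{CW}.

\subsection{Notations and conventions}

We set $\scal n=(1+|n|^2)^{1/2}$. The pairing $\scal{f,g}=\int fg$ is bilinear, and is taken in space or in space-time according to the context. There are three absolute constants
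\[
0<\eps\ll\eta\ll\sigma:=10^{-7},
\]
chosen from right to left, and we always assume $\alpha\le1+\eps$. Constants in $\lesssim$ may depend on $\lambda,\beta,\chi,\eps,\eta$. We write
\[
A\lessapprox B\ \text{ for }\ A\lesssim N^{C\eps}B,\qquad\qquad A\preceq B\ \text{ for }\ A\lesssim N^{C\eta}B,
\]
where the constant $C$ in the exponent is absolute; in particular it does not depend on $\eps$ or $\eta$. The integer $N$ is large.

\subsection{Organization of the article}

Section~\ref{sec:prelim} introduces the function spaces and the linear estimates. Theorem~\ref{th:measure} is proved in Section~\ref{sec:measure}, and Theorem~\ref{th:main} in Section~\ref{sec:dyn}. A multilinear estimate and the Gaussian moment bounds are proved in the two appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Function spaces}

Functions of $z=(t,x)$ which are supported in $0\le t\le3$ are regarded as functions on $\T^3$. For $\zeta=(n_0,n)\in\Z\times\Z^2$ let
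\[
|\zeta|=|n_0|+|n|,\qquad d(\zeta)=\big||n_0|-|n|\big|,\qquad\varrho(\zeta)=(1+|\zeta|)(1+d(\zeta)).
\]
Then $1+|\zeta|\le\varrho\le(1+|\zeta|)^2$ and
\begin{equation}\label{eq:submult}
d(\zeta+\zeta')\le d(\zeta)+|\zeta'|,\qquad\varrho(\zeta+\zeta')\le2\varrho(\zeta)\varrho(\zeta').
\end{equation}
The second inequality follows from the first by assuming $|\zeta'|\le|\zeta|$. For dyadic $\Lambda\ge1$, let $S_\Lambda$ be the sharp Fourier projection on $\{\varrho\le\Lambda\}$, and let $\Delta_\Lambda=S_\Lambda-S_{\Lambda/2}$. Above each $|n|\le\Lambda$ this set has $O(\Lambda/\scal n)$ points. Hence
\begin{equation}\label{eq:count}
\sum_{\varrho(\zeta)\le\Lambda}\scal n^{-1}\lesssim\Lambda\log(2\Lambda),\qquad\#\{\varrho\le\Lambda\}\lesssim\Lambda^2,\qquad\|S_\Lambda f\|_{L^\infty}\lesssim\Lambda\|f\|_{L^2}.
\end{equation}
We use a Bourgain space $X$ and an $L^\infty$ analogue $\cB$:
\[
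\|f\|_X=\|\varrho^{1/2}\widehat f\,\|_{\ell^2},\qquad
\|f\|_\cB=\inf\Big\{\sum_\Lambda\Lambda^{\frac12-\eta}\|f_\Lambda\|_{L^\infty}:\ f=\sum_\Lambda f_\Lambda,\ f_\Lambda=S_\Lambda f_\Lambda\Big\}.
\]
The dual $X^*$ has weight $\varrho^{-1/2}$. From \eqref{eq:submult}, a Littlewood--Paley decomposition and \eqref{eq:count}, respectively, we get
\begin{equation}\label{eq:B}
\|fg\|_\cB\le2\|f\|_\cB\|g\|_\cB,\qquad\|f\|_\cB\lesssim\|f\|_{C^1},\qquad\|S_\Lambda f\|_\cB\lesssim\Lambda\|f\|_X.
\end{equation}
A real function $f$ is called \emph{admissible} if $\|\Delta_\Lambda f\|_{L^\infty}\le10N^{\eta^2}\Lambda^{-1/2}$ for all $\Lambda$.

\begin{lem}\label{le:exp}
If $f$ is admissible, then $\|f\|_\cB+\|e^{\pm i\beta f}\|_\cB\preceq1$.
\end{lem}

\begin{proof}
The bound on $f$ is immediate. Take $\Lambda\sim N^\eta$. Then $\|f-S_\Lambda f\|_\cB\lesssim N^{\eta^2}\Lambda^{-\eta}\lesssim1$, and the power series gives $\|e^{\pm i\beta(f-S_\Lambda f)}\|_\cB\lesssim1$. Since $S_\Lambda f$ is real, $\|e^{\pm i\beta S_\Lambda f}\|_{C^1}\lesssim N^{\eta^2}\Lambda$. We conclude by \eqref{eq:B}.
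\end{proof}

\subsection{The linear propagator}

Let $m_0^2=1-\varkappa^2/4$ and $\omega_n=(m_0^2+|n|^2)^{1/2}$. For $0<t\le2$, the multiplier $e^{-\varkappa t/2}\sin(t\omega_n)/\omega_n$ has the kernel
\[
G(t,x)=e^{-\varkappa t/2}\,\frac{\cos\big(m_0\sqrt{t^2-|x|^2}\big)}{2\pi\sqrt{t^2-|x|^2}}\,\one_{|x|<t}.
\]
Consequently
\begin{equation}\label{eq:G}
|\widehat G(t,n)|\lesssim\scal n^{-1},\qquad\|G(t)\|_{L^1}\le t,\qquad\|G(t,\cdot+y)-G(t)\|_{L^1}\lesssim|y|^{1/2}.
\end{equation}
For the last bound, integrate $|G|$ within distance $3|y|$ of the circle $|x|=t$, and $|y||\nabla G|$ elsewhere.

Fix $\chi_0\in C_c^\infty((-2,2))$ equal to $1$ on $[0,1]$. Let $\cI$ be the convolution on $\T^3$ with $\one_{t>0}\chi_0(t)G(t,x)$. Its symbol is $(b(n_0-\omega_n)-b(n_0+\omega_n))/2i\omega_n$, where $b$ is the Fourier transform of $\one_{t>0}\chi_0e^{-\varkappa t/2}$. Since $|b(r)|\lesssim\scal r^{-1}$ and $|b'(r)|\lesssim\scal r^{-2}$, this symbol is $O(\varrho^{-1})$. In particular $\cI:X^*\to X$ is bounded. We put $G_J=\Pi_J^2G$ and $\cI_J=\Pi_J^2\cI$.

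\subsection{Scale decomposition of the free field}\label{sec:scales}

Let $\Psi$ solve \eqref{eq:SG} with $\lambda=0$. Under $\vec\mu\otimes\PP$ it is a stationary Gaussian field, whose $n$-th mode has time correlation
\[
c_n(t)=e^{-\varkappa|t|/2}\Big(\cos(\omega_nt)+\frac{\varkappa\sin(\omega_n|t|)}{2\omega_n}\Big)=e^{-\varkappa|t|/2}\cos(|n|t)+O(\scal n^{-1}),\qquad|t|\le1.
\]
Let $\varphi_1=\chi$, and $\varphi_L=\chi(\cdot/L)-\chi(2\,\cdot/L)\ge0$ for dyadic $L\ge2$. In law, $\Psi=\sum_L\Psi_L$, where the $\Psi_L$ are independent and $\Psi_L$ is distributed as $\varphi_L^{1/2}(D)\Psi$. Given a truncation parameter $J$, the field $\psi_L=\Pi_J\Psi_L$ has covariance
\[
C_L(t,x)=\frac1{4\pi^2}\sum_n\varphi_L(n)\chi(n/J)^2\scal n^{-2}c_n(t)e^{in\cdot x}.
\]
Only scales $L\le4J$ occur, and $\psi_L=\Psi_L$ for $L\le J/2$. Let $|z|=|t|+|x|$. Poisson summation and the usual stationary phase bound for $e^{it|\nabla|}$ on $\R^2$ give, for $|t|\le1$ and uniformly in $J$,
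\begin{equation}\label{eq:CL}
|\widehat{C_L}(t,n)|\lesssim L^{-2}\one_{|n|\le L},\qquad|C_L(z)|\lesssim\scal{L|z|}^{-1/2},\qquad|C_L(0,x)|\lesssim\scal{Lx}^{-4}.
\end{equation}
(The error term in $c_n$ contributes $O(L^{-1})$ to $C_L$.) Also $|C_L|\le C_L(0)$, $C_L(z)\ge0$ when $L|z|$ is small, and $\beta^2\sum_{L<L'\le L''}C_{L'}(0)\le2\alpha\log(L''/L)+O(1)$. Summing over scales, we find that $C_{>L}=\sum_{L'>L}C_{L'}$ satisfies, for $\frac12\le L\le4J$ and $0\le t\le1$,
\begin{equation}\label{eq:tail}
C_{>L}\ge-C,\qquad
\begin{cases}
|C_{>L}(t,x)|\lesssim(Lt)^{-1/2}&\text{if }Lt\ge1,\\
e^{\beta^2|C_{>L}(t,x)|}\lesssim\big(L(t+J^{-1})\big)^{-2\alpha}&\text{if }Lt\le1.
\end{cases}
\end{equation}
In the same way, at equal times,
\begin{equation}\label{eq:static}
|C_{>L}(0,x)|\lesssim(L|x|)^{-4}\ \text{ if }L|x|\ge1,\qquad e^{\beta^2C_{>L}(0,x)}\lesssim(L|x|)^{-2\alpha}\ \text{ if }L|x|\le1.
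\end{equation}
These bounds also hold for real $L\ge1$, if $C_{>L}$ is defined with the factor $1-\chi(n/L)$.

\section{Convergence of the Gibbs measure}\label{sec:measure}

\subsection{The effective potential}

Let $(\phi_r)_{r\ge1}$ be the Gaussian process with independent increments such that $\phi_r$ has covariance $\chi(D/r)(1-\Delta)^{-1}$. Then $\phi_1$ is constant in $x$, $\phi_\infty$ has law $\mu$, and $\phi_r$ and $\phi_\infty$ have the same modes $|n|\le r/2$. The $r$-derivative $\dot C_r$ of the covariance is a non-negative multiplier of size $O(r^{-3})$, supported in $|n|\le r$. For a potential $V$ we define
\[
W^1_r(\phi_r)=\E[V(\phi_\infty)\,|\,\phi_r],\qquad W^2_r(\phi_r)=-\tfrac12\Var(V(\phi_\infty)\,|\,\phi_r).
\]

\begin{lem}\label{le:polchinski}
Let $V=V_J$, or $V=V_J-aV_M$ with $0\le a\le1$ and $J\ge2M$. Then, uniformly in all parameters and in $\phi_L$,
\[
\log\E\big[e^{-V(\phi_\infty)}\,\big|\,\phi_L\big]=-W^1_L(\phi_L)-W^2_L(\phi_L)+O(L^{-1/2}).
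\]
\end{lem}

\begin{proof}
Take first $V=V_J$, and let $g_r=\exp(\frac{\beta^2}2\E|\Pi_J\phi_r(0)|^2)\lesssim r^\alpha$. Gaussian integration gives $W^1_r(\phi)=-\frac{\lambda g_r}\beta\int\cos(\beta\Pi_J\phi)$ and
\begin{equation}\label{eq:W2}
W^2_r(\phi)=-\frac{\lambda^2}{4\beta^2}\sum_\pm\iint k^\pm_r(x-y)\cos\big(\beta\Pi_J\phi(x)\mp\beta\Pi_J\phi(y)\big)\,{\rm d}x\,{\rm d}y,
\end{equation}
where $k_r^\pm=g_r^2(e^{\pm\beta^2C_{>r}(0,\cdot)}-1)$. By \eqref{eq:tail} and \eqref{eq:static},
\begin{equation}\label{eq:k}
\int|x||k_r^+(x)|\,{\rm d}x\lesssim r^{2\alpha-3},\qquad\int|k_r^-(x)|\,{\rm d}x\lesssim r^{2\alpha-2}.
\end{equation}
If $f$ has frequencies $|n|\le r$, then $\|f(\cdot+x)-f\|_{L^2}\le r|x|\|f\|_{L^2}$. Hence, uniformly in $\phi$,
\begin{equation}\label{eq:grad}
|\scal{\nabla W^1_r,f}|\lesssim r^\alpha\|f\|_{L^2},\qquad|\scal{\nabla W^2_r,f}|\lesssim r^{2\alpha-2}\|f\|_{L^2}.
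\end{equation}
For $V=V_J-aV_M$ there is also a cross term of the form \eqref{eq:W2}, with one $\Pi_J$ replaced by $\Pi_M$. It satisfies \eqref{eq:grad} as well. Indeed, for $r\le M/2$ we have $\Pi_Jf=\Pi_Mf$. For $r>M/2$ the cross covariance is bounded, so both kernels have $L^1$ norm $O(r^{2\alpha-2})$.

The process $W^1_r(\phi_r)$ is a martingale, and $W^2_r(\phi_r)$ has drift $\frac12\scal{\nabla W^1_r,\dot C_r\nabla W^1_r}$. By It\^o's formula, the drift of $e^{-W^1_r-W^2_r}$ is this exponential multiplied by
\[
\scal{\nabla W^1_r,\dot C_r\nabla W^2_r}+\tfrac12\scal{\nabla W^2_r,\dot C_r\nabla W^2_r}=O(r^{3\alpha-5})=O(r^{-3/2}).
\]
Since $W^1_r+W^2_r=V$ for $r\ge2J$, the claim follows from Gronwall's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{th:measure}}

For $V=V_J$ let $U_{L,J}=W^1_L(\phi_L)+W^2_L(\phi_L)-W^2_L(0)$. The martingale $W^1$ is bounded at $r=1$, and its bracket up to $L$ is $\lesssim\int_1^Lr^{2\alpha-3}{\rm d}r\lesssim L^{3\eps}$. By \eqref{eq:k},
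\[
|W^2_L(\phi_L)-W^2_L(0)|\lesssim L^{2\alpha-3}\|\nabla\phi_L\|_{L^2}+L^{2\alpha-2}.
\]
Here $\|\nabla\phi_L\|_{L^2}$ is a $1$-Lipschitz function of a standard Gaussian vector, with mean $O(L)$. Thus $\E e^{\pm2U_{L,J}}\le e^{CL^{3\eps}}$. By Lemma~\ref{le:polchinski}, for $A$ depending on the modes $|n|\le L/2$,
\begin{equation}\label{eq:nuA}
\nu_J(A)=e^{O(L^{-1/2})}\,\frac{\E[\one_Ae^{-U_{L,J}}]}{\E\,e^{-U_{L,J}}}.
\end{equation}
The inequalities of Cauchy--Schwarz and Jensen now give \eqref{eq:marginal} for finite $J$. Since $U_{2J,J}=V_J$, they also give \eqref{eq:density}.

For fixed $L$, $U_{L,J}$ converges pointwise as $J\to\infty$, by \eqref{eq:static} and dominated convergence. So $e^{-U_{L,J}}$ converges in $L^1$. As $L$ is arbitrary in \eqref{eq:nuA}, every finite-dimensional marginal of $\nu_J$ converges in total variation, and \eqref{eq:marginal} passes to the limit. Under $\mu$, the $L^2$ norm of the dyadic block of $u$ at frequency $L$ exceeds a large constant with probability at most $e^{-cL^2}$. With \eqref{eq:marginal} this gives tightness in $H^{-s}$, hence weak convergence.

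Finally let $\alpha\ge1$ and $\lambda\neq0$, so that $v_M:=\int_{\T^2}(|x|+M^{-1})^{-2\alpha}{\rm d}x\to\infty$. Since $\phi_1$ is constant, $W_1^1(\phi_1)$ and $W_1^2(\phi_1)-W_1^2(0)$ are bounded. Lemma~\ref{le:polchinski} with $L=1$ therefore gives $\log\E e^{-V}=\frac12\Var V+O(1)$. For $J\ge2M$ it follows that
\[
\log\E^{\nu_J}e^{aV_M}=\tfrac{a^2}2\Var V_M-a\Cov(V_J,V_M)+O(1).
\]
The variance and the covariance are both of the form $\frac{\lambda^2}{\beta^2}\iint(\cosh\beta^2\Gamma(x-y)-1)$, with $\Gamma(x)=-\frac1{2\pi}\log(|x|+M^{-1})+O(1)$. So both are comparable to $v_M$ for large $M$. Fixing $a$ small and letting $J\to\infty$, we get $\nu(V_M\ge-cv_M)\to0$ for some $c>0$. On the other hand $\mu(V_M\ge-cv_M)\to1$ by Chebyshev's inequality. Hence the two measures are mutually singular. \qed

\section{The wave dynamics}\label{sec:dyn}

\subsection{More notations and the two main propositions}

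Let $N\le N'\le N^2$ be integers, $J\in\{N,N'\}$ and $\tau\in[0,\frac12]$. The solutions $u_N$, $u_{N'}$ and $\Psi$ are taken with the same data and noise. For $k=\pm1$ and real $f$ we set
\[
\Theta_J^k=\one_{[0,\tau]}(t)\,\gamma_Je^{ik\beta\Pi_J\Psi},\qquad F_J(f)=\lambda\im(\Theta_J^1e^{i\beta f}),\qquad F_J^{(j)}(f)=\lambda\beta^j\im(i^j\Theta_J^1e^{i\beta f}).
\]
Note that $|\Theta^k_J|\le N^3$. Define
\[
w_J=-\cI_J\big(\one_{[0,\tau]}\lambda\gamma_J\sin(\beta\Pi_Ju_J)\big).
\]
It coincides with $\Pi_J(u_J-\Psi)$ on $[0,\tau]$, so on all of $\T^3$
\begin{equation}\label{eq:w}
w_J+\cI_JF_J(w_J)=0.
\end{equation}
As an element of $X$, $w_J$ is continuous in $\tau$ and vanishes for $\tau=0$. The linearisation of \eqref{eq:w} is the operator $\cL_J=1+\cI_JF_J'(w_J)$ on $X$. We also need the bilinear forms
\[
Q_J^{k,l}(\phi_1,\phi_2)=\scal{\Theta^k_J\phi_1,\cI_J(\Theta^l_J\phi_2)},\qquad k,l=\pm1.
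\]

Let $R=N^{\eta^2}$. We say that $(\vec u_0,\xi)$ is \emph{$N$-good} if the following holds for all $N'$, $J$, $\tau$, $k$, $l$ as above.
\begin{itemize}
\item[(H1)] $|\scal{\Theta^k_J,f}|\le R\Lambda^{1/2}\|f\|_{L^1}$ whenever $f=S_\Lambda f$.
\item[(H2)] $|\scal{\Theta^k_J,fg}|\le RM^{1/2}D\|f\|_{L^2}\|g\|_{L^2}$ whenever $f$ and $g$ have spectrum in the set $\{|\zeta|\le M,\ d(\zeta)\le D\}$, with $M,D\ge1$.
\item[(H3)] $\|\Delta_\Lambda w_J\|_{L^\infty}\le R\Lambda^{-1/2}$ for all $\Lambda$.
\item[(H4)] For $\phi_1,\phi_2$ in the unit ball of $C^5(\T^3)$, the quantities $\scal{\Theta^k_{N'}-\Theta^k_N,\phi_1}$ and
\[
\mathcal E^{k,l}(\phi_1,\phi_2):=(Q^{k,l}_{N'}-Q^{k,l}_N)(\phi_1,\phi_2)-c_{N,N'}\one_{k=-l}\int_0^\tau\!\!\int_{\T^2}\phi_1\phi_2
\]
have modulus at most $N^{-1/100}$.
\end{itemize}
Here $c_{N,N'}$ is the deterministic constant defined in \eqref{eq:c}. Being $N$-good depends only on the modes $|n|\le N^2$ of the data and of the noise.

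\begin{prop}\label{pr:good}
Given $\eta$, if $\eps$ is small enough, then for large $N$ the set of pairs which are not $N$-good has $\vec\mu\otimes\PP$-measure at most $\exp(-N^{7\eps})$.
\end{prop}

\begin{prop}\label{pr:step}
The following holds if $\eta$ is a small enough absolute constant and $N$ is large. Let $(\vec u_0,\xi)$ be $N$-good and $\tau_0\le\frac12$. Suppose that $\|\cL_N^{-1}\|_{X\to X}\le N^\sigma$ for all $\tau\le\tau_0$. Then, for all $N\le N'\le N^2$ and $\tau\le\tau_0$,
\[
\|\Phi^{N'}_\tau(\vec u_0,\xi)-\Phi^N_\tau(\vec u_0,\xi)\|_{L^2\times H^{-1}}\le N^{-\sigma},\qquad\|\cL_{N'}^{-1}\|_{X\to X}\le N^{2\sigma}.
\]
\end{prop}

\subsection{Large deviation estimates}

Here and in Appendix~\ref{app:moments}, $p$ is any exponent comparable to $N^{7\eps}$, and $\|\cdot\|_p$ is the $L^p$ norm under the Gaussian law. Test functions $\phi$ live on $[0,1]\times\T^2$ and are extended by zero. We write $\phi^r=\phi(r+\cdot)$ and $\theta^k=\gamma_Je^{ik\beta\Pi_J\Psi}$. The next lemma only involves the linear solution. Its proof is in Appendix~\ref{app:moments}.

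\begin{lem}\label{le:moments}
The following bounds hold uniformly in $N'$, $J$ and $\tau$.
\begin{itemize}
\item[(a)] With $\cT(t)=\theta^k(t)\,\big(G_J(t)*\theta^l(0)\big)$, we have
\[
\|\scal{\theta^k,\phi}\|_p+\int_0^1\|\scal{\cT,\phi^r}\|_p\,{\rm d}r\lessapprox\|\phi\|_{L^2_tH_x^{-1/2}}.
\]
\item[(b)] Let $1\le M\le N^6$. Let $e_n=e^{i(q(n)t+n\cdot x)}$ and $e'_n=e^{i(q'(n)t+n\cdot x)}$, where $q,q':\Z^2\to\Z$ are deterministic. Then the matrix $A=(\scal{\Theta^k_J,e_ne'_{n'}})_{|n|,|n'|\le M}$ satisfies $\big\|\|A\|_{\rm op}\big\|_p\lessapprox M^{1/2}$.
\item[(c)] For $\phi_j=e^{i\zeta_j\cdot z}$, we have
\[
\|\scal{\Theta^k_{N'}-\Theta^k_N,\phi_1}\|_p\lessapprox N^{-1/2},\qquad\|\mathcal E^{k,l}(\phi_1,\phi_2)\|_p\lessapprox\scal{\zeta_1}N^{-1/80}.
\]
\end{itemize}
\end{lem}

Invariance transfers (a) to the nonlinear solution.

\begin{lem}\label{le:invariance}
We have $\|\scal{\gamma_Je^{\pm i\beta\Pi_Ju_J},\phi}\|_p\lessapprox\|\phi\|_{L^2_tH_x^{-1/2}}$.
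\end{lem}

\begin{proof}
Since $J^{3\eps}\lesssim p$, the bound \eqref{eq:density} and the Cauchy--Schwarz inequality give, for every random variable $Y$,
\begin{equation}\label{eq:transfer}
\|Y\|_p\lesssim\|Y\|_{L^{2p}(\vec\nu_J\otimes\PP)}\lesssim\|Y\|_{4p}.
\end{equation}
Write $\theta[f]=\gamma_Je^{i\beta\Pi_Jf}$. For $r\le t\le1$ let
\[
\Psi^r(t)=\Psi(t)-\lambda\int_0^r\Pi_JG(t-r')*\im\theta[u_J(r')]\,{\rm d}r'.
\]
This is the linear solution which has the same Cauchy data as $u_J$ at time $r$. In particular $\Psi^0=\Psi$ and $\Psi^r(r)=u_J(r)$. Differentiating $\theta[\Psi^r(t)]$ in $r$, we obtain the exact identity
\[
\theta[u_J(t)]=\theta[\Psi(t)]-i\beta\lambda\int_0^t\theta[\Psi^r(t)]\;\big(G_J(t-r)*\im\theta[\Psi^r(r)]\big)\,{\rm d}r.
\]
We test it against $\phi$ and use the first half of \eqref{eq:transfer} and Minkowski's inequality. Under $\vec\nu_J\otimes\PP$, the data of $u_J$ at time $r$ have law $\vec\nu_J$ and are independent of the later noise. So $\Psi^r(r+\cdot)$ has the same law as $\Psi$, for every $r$. By the second half of \eqref{eq:transfer}, each term is then bounded by Lemma~\ref{le:moments}(a). The other sign follows by conjugation.
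\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:good}]
Since $|\Theta^k_J|\le N^3$, (H1) is trivial for $\Lambda\ge N^6$, and (H2) is trivial for $M\ge N^6$ or $D\ge N^3$. The spectrum of $\Delta_\Lambda w_J$ has $O(N^4\Lambda^{1/2})$ points. Thus $\|\Delta_\Lambda w_J\|_{L^\infty}\lesssim N^5\Lambda^{-3/4}$, which gives (H3) for $\Lambda\ge N^{20}$. We consider the remaining ranges, first for fixed $N'$ and $\tau$.

Let $m$ be a bounded multiplier supported in $\{\varrho\le\Lambda\}$. By \eqref{eq:count}, the value of $m(D)(\one_{[0,\tau]}f)$ at a point is $\scal{f,\phi}$ for some $\phi$ with $\|\phi\|_{L^2H^{-1/2}}\lessapprox\Lambda^{1/2}$. By Lemmas~\ref{le:moments}(a) and~\ref{le:invariance}, Fubini's theorem and Bernstein's inequality from $L^p(\T^3)$ to $L^\infty$,
\[
\big\|\|m(D)(\one_{[0,\tau]}f)\|_{L^\infty}\big\|_p\lessapprox\Lambda^{1/2}\qquad\text{for }f=\theta^k\text{ and }f=\gamma_J\sin(\beta\Pi_Ju_J).
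\]
The choices $m(D)=S_\Lambda$ and $m(D)=\Lambda\Delta_\Lambda\cI_J$ give the moment versions of (H1) and (H3).

For (H2), split $f$ and $g$ into $O(D)$ orthogonal pieces, each with spectrum on a graph $n_0=\pm\lfloor|n|\rfloor+j$. Then apply Lemma~\ref{le:moments}(b) and the Cauchy--Schwarz inequality. For (H4), expand $\phi_1$ and $\phi_2$ in Fourier series, whose coefficients are $O(\scal\zeta^{-5})$, and apply Lemma~\ref{le:moments}(c).

Take $p=2N^{7\eps}$. A random variable exceeds $e$ times its $L^p$ norm with probability at most $e^{-p}$. We take a union bound over $N'$, the dyadic values of $\Lambda,M,D$, the graphs, and $\tau\in N^{-300}\Z$. These are polynomially many events. Intermediate values of $\tau$ are covered because each quantity changes by at most $N^{100}|\tau-\tau'|^{1/2}$ when $\tau$ is replaced by $\tau'$. It remains to choose $\eps$ so small that the loss $N^{C\eps}$ is less than $R^{1/2}$ and $N^{1/1000}$.
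\end{proof}

\subsection{Comparison of two truncations -- proof of Proposition~\ref{pr:step}}

This subsection is deterministic. We assume that $(\vec u_0,\xi)$ is $N$-good, and $O(a)$ stands for a term whose norm is $\preceq a$. Forces are measured in $X^*$ and solutions in $X$. The main tool is the following estimate, proved in Appendix~\ref{app:multi}.

\begin{lem}\label{le:multi}
Let $f$ be admissible, $0\le j\le3$ and $m\le4$. Then
\[
|\scal{F_J^{(j)}(f),f_1\cdots f_m}|\preceq\prod_i\|f_i\|,
\]
where at most two of the $f_i$ are measured in $X$, and the others in $\cB$. If two of the $f_i$ are annihilated by $S_\Lambda$, with $\Lambda\le N$, the right hand side can be multiplied by $\Lambda^{-1/20}$.
\end{lem}

Fix dyadic numbers $K$, $K_1$ and small quantities $\delta$, $\delta_1$ by
\[
K\sim N^{1/2000},\qquad\delta=K^{-1/20},\qquad K_1\sim\delta^{-1/4},\qquad\delta_1=K_1^{-1/20}\lesssim N^{-3\sigma}.
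\]
Let $P=S_K$, $P^\perp=1-P$ and $\cI_J^\perp=P^\perp\cI_J$. Note that $P\cI_J=P\cI$. We also write $g_\lo=S_{K_1}g$ and $g_\hi=g-g_\lo$. Decompose
\[
w_N=v+h,\qquad w_{N'}=v'+h',\qquad v=Pw_N,\qquad v'=Pw_{N'},\qquad y=v'-v.
\]
By (H3), these functions are admissible, and so are all the intermediate points in the Taylor formulas below. By \eqref{eq:w} and Lemma~\ref{le:multi}, their $X$ norms are $\preceq1$.

\medskip\noindent$\bullet$ \textbf{Step 1: The effective force.}
Define
\[
\cF_J(f)=F_J(f)-F_J'(f)\,\cI_J^\perp F_J(f).
\]
Let $g\in\{h,h'\}$. In the Taylor remainder of each of the next two expansions, two factors are annihilated by $P$; in the second, one of them is the test function. Thus Lemma~\ref{le:multi} gives
\begin{equation}\label{eq:taylor}
F_J(v'+g)=F_J(v')+F'_J(v')g+O(\delta),\qquad\cI_J^\perp F_J(v'+g)=\cI_J^\perp F_J(v')+O(\delta).
\end{equation}
Applying $P^\perp$ and then $P$ to \eqref{eq:w} with $J=N'$, we deduce
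\begin{equation}\label{eq:reduced}
h'=-\cI^\perp_{N'}F_{N'}(v')+O(\delta),\qquad v'+P\cI\cF_{N'}(v')=O(\delta).
\end{equation}
We claim that, for $g=Pg$ with $\|g\|_X\le1$, the three differences
\begin{equation}\label{eq:compare}
P(\cF_{N'}-\cF_N)(v'),\qquad P(D\cF_{N'}-D\cF_N)(v')g,\qquad P(F'_{N'}-F'_N)(v')g
\end{equation}
are $O(\delta)$ in $X^*$. Test them against $\phi=P\phi$ with $\|\phi\|_X\le1$. We have
\[
\scal{F'_J(v')\,\cI_JF_J(v'),\phi}=\frac{\lambda^2\beta}{4i}\sum_{k,l=\pm1}l\,Q_J^{k,l}\big(e^{ik\beta v'}\phi,\,e^{il\beta v'}\big).
\]
The local term in (H4) contributes a multiple of $\sum_ll\int_0^\tau\!\int\phi=0$. After differentiation in the direction $g$ it carries the factor $k+l=0$. So $c_{N,N'}$ drops out in both cases.

We have $\|v'\|_{C^j}\preceq K^j$ and $\|g\|_{C^j}+\|\phi\|_{C^j}\lesssim K^{j+1}$. Hence the pairs of test functions which occur satisfy $\|\phi_1\|_{C^5}\|\phi_2\|_{C^5}\preceq K^{12}$. To pass from $\cI_J$ to $\cI_J^\perp$, we subtract $O(K^2)$ products $\scal{\Theta^k_J,\phi_1e^{i\zeta\cdot z}}\scal{\Theta^l_J,\phi_2e^{-i\zeta\cdot z}}$, with bounded coefficients and $\varrho(\zeta)\le K$. These products, and the terms which are linear in $\Theta_J^k$, are compared using the first half of (H4) and the bound $|\scal{\Theta_J^k,f}|\preceq\|f\|_{C^1}$, which follows from (H1) and $|\Theta_J^k|\le N^3$. The total error is $\preceq K^{14}N^{-1/100}\le\delta$, as claimed.

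\medskip\noindent$\bullet$ \textbf{Step 2: Bootstrap argument.}
Suppose that for some $\tau\le\tau_0$
\begin{equation}\label{eq:boot}
\|y\|_X\le\delta^{1/2}.
\end{equation}
In this step $F=F_N$, $\cI^\perp=\cI_N^\perp$ and $w=w_N$. For admissible $f$ and every $g\in X$, we have
\begin{equation}\label{eq:y}
\|F''(f)\,y\,g\|_{X^*}\preceq\delta_1\|g\|_X.
\end{equation}
To see this, write $yg=yg_\lo+y_\lo g_\hi+y_\hi g_\hi$. In the first two terms we put the low factor in $\cB$, and \eqref{eq:B} gives the factor $K_1\delta^{1/2}\lesssim\delta_1$. In the third we put $y_\hi$ in $\cB$ and use the gain $K_1^{-1/20}$ of Lemma~\ref{le:multi}.

Now define $\tilde y=-\cI^\perp(F(w+y)-F(w))$. By Lemma~\ref{le:multi}, $\|\tilde y\|_X\preceq\|y\|_X$. Since $w+y=v'+h$ and $h=-\cI^\perp F(w)$, \eqref{eq:taylor} gives
\begin{equation}\label{eq:hy}
h+\tilde y=-\cI^\perp F(v')+O(\delta).
\end{equation}
By \eqref{eq:y} and Lemma~\ref{le:multi}, each of
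\[
F(w+y)-F(w)-F'(w)y,\qquad(F'(w)-F'(v'))\tilde y,\qquad P^\perp(F'(w)\tilde y)
\]
is $O(\delta_1\|y\|_X)$. For the second one we used $w-v'=h-y$. It follows that $P^\perp\cL_N(y+\tilde y)=O(\delta_1\|y\|_X)$. Using $v=-P\cI F(w)$, then \eqref{eq:taylor} and \eqref{eq:hy}, we also get
\begin{align*}
P\cL_N(y+\tilde y)&=v'+P\cI\big(F(v'+h)+F'(v')\tilde y\big)+O(\delta_1\|y\|_X)\\
&=v'+P\cI\cF_N(v')+O(\delta+\delta_1\|y\|_X).
\end{align*}
By \eqref{eq:reduced} and \eqref{eq:compare}, $v'+P\cI\cF_N(v')=O(\delta)$. The hypothesis on $\cL_N$ now yields
\[
\|y\|_X\le\|y+\tilde y\|_X\preceq N^\sigma(\delta+\delta_1\|y\|_X).
\]
If $\eta$ is small and $N$ is large, this implies $\|y\|_X\le\frac12\delta^{1/2}$. By continuity in $\tau$, \eqref{eq:boot} holds for all $\tau\le\tau_0$.

To return to the solutions, let $\overline w_J=-\Pi_J\cI F_J(w_J)$. Then $P\overline w_J=Pw_J$ and $\|P^\perp\overline w_J\|_{L^2}\le K^{-1/2}\|\overline w_J\|_X\preceq K^{-1/2}$. So $\|\overline w_{N'}-\overline w_N\|_{L^2(\T^3)}\lesssim\delta^{1/2}$. On $[\tau,\tau+\frac12]$ this difference solves the homogeneous linear equation with data $\Phi^{N'}_\tau-\Phi^N_\tau$. Solutions of $\ddot a+\varkappa\dot a+\scal n^2a=0$ satisfy
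\[
|a(0)|^2+\scal n^{-2}|\dot a(0)|^2\lesssim\int_0^{1/2}|a(t)|^2{\rm d}t
\]
uniformly in $n$. The first conclusion of the proposition follows.

\medskip\noindent$\bullet$ \textbf{Step 3: The linearised operator.}
Let $(J,f)$ be $(N,h)$ or $(N',h')$, and let $\cL=1+\cI_JF_J'(v'+f)$. By \eqref{eq:hy} and \eqref{eq:boot}, or by \eqref{eq:reduced},
\begin{equation}\label{eq:slave}
f=-\cI_J^\perp F_J(v')+O(\delta^{1/2}).
\end{equation}
By Lemma~\ref{le:multi}, $\|\cL\|\preceq1$ and $P^\perp\cL P^\perp=P^\perp+O(\delta)$. So the Schur complement
\[
\mathcal S=P\cL P-P\cL P^\perp(P^\perp\cL P^\perp)^{-1}P^\perp\cL P
\]
is well defined on $PX$. Let $g=Pg$ with $\|g\|_X\le1$. Expanding as in \eqref{eq:taylor}, we find
\[
\mathcal Sg=g+P\cI\Big(F'_J(v')g+F''_J(v')fg-F'_J(v')\,\cI_J^\perp\big(F'_J(v')g\big)\Big)+O(\delta).
\]
The contribution of $g_\hi$ to the last two terms in the bracket is $O(\delta_1)$, by Lemma~\ref{le:multi}. In $F_J''(v')fg_\lo$ we substitute \eqref{eq:slave}, putting $g_\lo$ in $\cB$. This costs $O(K_1\delta^{1/2})$. Therefore
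\[
\mathcal S=\cA_J+O(\delta_1),\qquad\cA_Jg:=g+P\cI\big(D\cF_J(v')g_\lo+F_J'(v')g_\hi\big).
\]
By \eqref{eq:compare}, $\cA_{N'}-\cA_N=O(\delta)$. So the two Schur complements differ by $O(\delta_1)$.

For $(J,f)=(N,h)$, \eqref{eq:y} shows that $\cL-\cL_N=O(\delta_1)$. Hence $\|\cL^{-1}\|\le2N^\sigma$, and $\mathcal S^{-1}=P\cL^{-1}P$ obeys the same bound. For $(J,f)=(N',h')$ we have $\cL=\cL_{N'}$, and a Neumann series gives $\|\mathcal S^{-1}\|\le4N^\sigma$. The block inversion formula then gives $\|\cL_{N'}^{-1}\|\preceq N^\sigma$. This is at most $N^{2\sigma}$ if $\eta$ is small, which completes the proof. \qed

\subsection{Proof of Theorem~\ref{th:main}}

Fix $\eta$ by Proposition~\ref{pr:step}, and then $\eps$ by Proposition~\ref{pr:good}. For a large integer $N_0$, let $N_j=N_0^{2^j}$ and $\tau_0=N_0^{-4}$. Let $\Sigma=\Sigma(N_0)$ be the set of pairs which are $N_j$-good for every $j\ge0$. We apply \eqref{eq:marginal} with the velocity and the noise fixed, and use Jensen's inequality. This gives
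\begin{equation}\label{eq:Sigma}
(\vec\nu_J\otimes\PP)(\Sigma^c)\le\sum_j\exp\big(CN_j^{6\eps}-\tfrac12N_j^{7\eps}\big)\le e^{-N_0^\eps}\qquad\text{for all }J\le\infty.
\end{equation}

Since $X\subset L^4_tL^2_x$, we have $\|\cL_{N_0}-1\|_{X\to X}\lesssim N_0^\alpha\tau^{1/2}$. Hence $\|\cL_{N_0}^{-1}\|\le2\le N_0^\sigma$ for $\tau\le\tau_0$. Because $N_j^{2\sigma}=N_{j+1}^\sigma$, Proposition~\ref{pr:step} applies on $\Sigma$ to each $N_j$ in turn. We obtain
\begin{equation}\label{eq:local}
\sup_{t\le\tau_0}\|\Phi_t^J-\Phi_t^{N_j}\|_{L^2\times H^{-1}}\le2N_j^{-\sigma}\qquad\text{on }\Sigma,\text{ for all }J\ge N_j.
\end{equation}
So on $\Sigma$ the flows have a limit $\Phi^\infty$ on $[0,\tau_0]$, and \eqref{eq:local} also holds with $J=\infty$.

We globalise by a version of Bourgain's argument \cite{Bo}. Let $\vec u_J=\Phi^J(\vec u_{0,J},\xi)$ be as in (2). Fix $T$, and put $m=\lceil T/\tau_0\rceil$ and $t_i=i\tau_0$. Let $B_J$ be the event that $(\vec u_J(t_i),\xi(t_i+\cdot))\notin\Sigma$ for some $i<m$. By invariance and \eqref{eq:Sigma}, it has probability at most $me^{-N_0^\eps}$. On $[0,1]$ the flow $\Phi^{N_j}$ is Lipschitz in the data, with a deterministic constant $\ell_j$. So outside $B_J\cup B_{J'}$, for $J,J'\ge N_j$,
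\begin{equation}\label{eq:glue}
\sup_{t_i\le t\le t_{i+1}}\|\vec u_J(t)-\vec u_{J'}(t)\|_{\cH^{-s}}\le4N_j^{-\sigma}+\ell_j\|\vec u_J(t_i)-\vec u_{J'}(t_i)\|_{\cH^{-s}}.
\end{equation}
Since $j$ is arbitrary, an induction on $i$ shows that $\one_{(B_J\cup B_{J'})^c}\sup_{t\le T}\|\vec u_J-\vec u_{J'}\|_{\cH^{-s}}$ tends to $0$ in probability as $J,J'\to\infty$. Also $me^{-N_0^\eps}\to0$ as $N_0\to\infty$. So $(\vec u_J)$ is Cauchy in probability. Its limit $\vec u$ has law $\vec\nu$ at each time $t$, and $\vec u(t)$ is independent of the later noise.

Define $B_\infty$ from $\vec u$ in the same way. It obeys the same bound. The estimate \eqref{eq:glue} remains true if $\vec u_{J'}$ is replaced on $[t_i,t_{i+1}]$ by the local limit $\Phi^\infty$ started from $\vec u(t_i)$. Let $J\to\infty$. Outside an event of probability $2me^{-N_0^\eps}$, the process $\vec u$ agrees on $[0,T]$ with the $m$-fold concatenation of $\Phi^\infty$ started from $\vec u_0$. These probabilities are summable in $N_0$. By the Borel--Cantelli lemma, the concatenations stabilise as $N_0\to\infty$. They define a measurable map $\Phi$, independent of the sequence $(\vec u_{0,J})$, with $\vec u=\Phi(\vec u_0,\xi)$.

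This proves (1), (2) and the invariance of $\vec\nu$. The flow property follows by applying (2) to the data $\vec u_J(r)$ and the noise $\xi(r+\cdot)$. \qed

\appendix

\section{The multilinear estimate}\label{app:multi}

\begin{proof}[Proof of Lemma~\ref{le:multi}]
By Lemma~\ref{le:exp}, we may treat $e^{\pm i\beta f}$ as one more factor in $\cB$. After adding factors equal to $1$, we must bound $\scal{\Theta^k_J,f_1\cdots f_5}$, where two factors have unit norm in $X$ and three have unit norm in $\cB$.

Decompose each factor according to $\Lambda$, using $\Delta_\Lambda$ in $X$ and a nearly optimal decomposition in $\cB$. Then apply smooth Littlewood--Paley projectors to $1+|\zeta|\sim M$. We get pieces $g_i$ with spectrum in
\[
1+|\zeta|\sim M_i\lesssim\Lambda_i,\qquad1+d(\zeta)\lesssim D_i:=\Lambda_i/M_i.
\]
Their norms, in $L^2$ or $L^\infty$ respectively, are $O(\Lambda_i^{\eta-1/2})$. Let $\Lambda_*=\prod_i\Lambda_i$. Since $|\Theta_J^k|\le N^3$, the terms with $\Lambda_*>N^{20}$ sum to $O(N^{-1})$. There remain $O(\log^{10}N)$ terms, and for them $\Lambda_*^\eta\preceq1$.

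Fix one such term, and relabel so that $M_1\ge\dots\ge M_5$. By \eqref{eq:submult}, the product has spectrum in
\[
\varrho\lesssim M_1(D_1+M_2)\sim\Lambda_*/B,\qquad B:=\min(D_1,M_2)\,D_2\Lambda_3\Lambda_4\Lambda_5\gtrsim1.
\]
By (H1) and H\"older's inequality, the term is $\preceq B^{-1/2}$. This proves the first assertion.

If two factors are annihilated by $S_\Lambda$, then $M_2\gtrsim\Lambda^{1/2}$. When $D_1\ge M_2$ we have $B\gtrsim M_2$, which is enough. Otherwise $g_1$ and $g_2\cdots g_5$ both have spectrum in $\{|\zeta|\lesssim M_1,\ d(\zeta)\lesssim B\}$. By \eqref{eq:count}, $\|g_2\cdots g_5\|_{L^2}\lesssim B\prod_{i\ge2}\|g_i\|_{L^2}$. So by (H2) the term is
\[
\preceq M_1^{1/2}B^2\Lambda_*^{-1/2}\lesssim B^2M_2^{-1/2}.
\]
Finally $\min(B^{-1/2},B^2M_2^{-1/2})\le M_2^{-1/10}\lesssim\Lambda^{-1/20}$.
\end{proof}

\section{Gaussian moment estimates}\label{app:moments}

We prove Lemma~\ref{le:moments}, using the decomposition of Section~\ref{sec:scales}. There are $O(\log N)$ scales, so sums over scales only cost factors which are absorbed by $\lessapprox$. Let $\cG_L$ be generated by $(\Psi_{L'})_{L'\le L}$, with $\cG_{1/2}$ trivial. Then
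\[
\theta^k_L:=\E[\theta^k\,|\,\cG_L]=\exp\big(ik\beta\psi_{\le L}+\tfrac{\beta^2}2\E\psi_{\le L}^2\big),\qquad\theta^k_{1/2}=1,\qquad|\theta^k_L|\lessapprox L.
\]
We use the Maurey--Pisier inequality \cite[Theorem 2.2]{Pisier}. Let $Y$ be a smooth function of a centred Gaussian field $\psi$, with values in a normed space, and let $\psi'$ be an independent copy of $\psi$. Then
\begin{equation}\label{eq:MP}
\|Y(\psi)-\E Y(\psi)\|_p\le\tfrac\pi2\|DY(\psi)\psi'\|_p.
\end{equation}
It is proved by differentiating $Y(\psi\sin a+\psi'\cos a)$ in $a\in[0,\frac\pi2]$. We always apply it to $\psi_L$, conditionally on the lower scales and on the copies introduced earlier.

\subsection{Products of independent fields}

For $L_1\ge\dots\ge L_j$ with $j\le5$, let $\pi_j=\psi^1_{L_1}\cdots\psi^j_{L_j}$. The upper indices denote copies which are independent of each other and of $\Psi$. We put $\pi_0=1$. The covariance of $\pi_j$ is $\Gamma=\prod_iC_{L_i}$.

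\begin{lem}\label{le:products}
For $j\ge1$ and $|t|\le1$,
\begin{equation}\label{eq:Gamma}
\|\widehat\Gamma(t)\|_{\ell^1}\lesssim\scal{L_jt}^{-\frac{j-1}2},\qquad\|\widehat\Gamma(t)\|_{\ell^\infty}\lesssim L_1^{-2}\scal{L_jt}^{-\frac{(j-2)_+}2}.
\end{equation}
Consequently, for deterministic $f$ and $\phi$,
\begin{align}
\|\scal{\pi_j(t),f}\|_p&\lessapprox L_1^{-1}\|f\|_{L^2_x},\label{eq:p1}\\
\|\scal{\pi_4,\phi}\|_p&\lessapprox L_1^{-1}L_4^{-1/2}\|\phi\|_{L^2_{t,x}},\label{eq:p2}\\
\big\|\|\pi_j\phi\|_{L^2_tH_x^{-1/2}}\big\|_p&\lessapprox L_1^{-1/2}\|\phi\|_{L^2_{t,x}}.\label{eq:p3}
\end{align}
\end{lem}

\begin{proof}
The spectrum of $\Gamma(t)$ lies in $|n|\le5L_1$. Hence
\[
\|\widehat\Gamma(t)\|_{\ell^1}\lesssim L_1\|C_{L_1}(t)\|_{L^2}\prod_{i\ge2}\|C_{L_i}(t)\|_{L^\infty},
\]
and \eqref{eq:CL} gives the first bound. The second follows from Young's inequality and the first bound for $\prod_{i\ge2}C_{L_i}$.

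By hypercontractivity it suffices to prove \eqref{eq:p1}--\eqref{eq:p3} for second moments. Up to constants and the squared norm of the test function, these are bounded respectively by
\[
\|\widehat\Gamma(0)\|_{\ell^\infty},\qquad\int_{-1}^1\|\widehat\Gamma(t)\|_{\ell^\infty}{\rm d}t,\qquad\|\widehat\Gamma(0)\|_{\ell^\infty}\sup_{n'}\sum_{|n|\le5L_1}\scal{n+n'}^{-1}.\qedhere
\]
\end{proof}

\subsection{The imaginary chaos}

\begin{lem}\label{le:first}
We have
\begin{align}
\|\scal{\theta^k_L(t),f}\|_p&\lessapprox\|f\|_{L^2_x},\label{eq:t1}\\
\|\scal{\theta^k_L-\theta^k_{L/2},\phi}\|_p&\lessapprox L^{-1/2}\|\phi\|_{L^2_{t,x}},\label{eq:t2}\\
\|\scal{\theta^k_L,\phi}\|_p&\lessapprox\|\phi\|_{L^2_tH_x^{-1/2}}.\label{eq:t3}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:MP}, any seminorm of $\theta^k_{L_1}-\theta^k_{L_1/2}$ is controlled in $L^p$ by the same seminorm of $\theta^k_{L_1}\pi_1$. With \eqref{eq:p1}, and after summing over $L_1\le L$, this gives \eqref{eq:t1}.

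We can write $\theta^k_{L_1}=1+\sum_{L_2\le L_1}(\theta^k_{L_2}-\theta^k_{L_2/2})$ and repeat the argument. After $m$ steps, the increment at scale $L=L_1$ is controlled by the fields
\begin{equation}\label{eq:iterate}
\pi_j\quad(1\le j<m)\qquad\text{and}\qquad\theta^k_{L_m}\pi_m.
\end{equation}
Take $m=4$. By \eqref{eq:p1} and \eqref{eq:p2}, these fields contribute $L^{-1}\|\phi\|_{L^2}$ and $L^{-1}L_4^{1/2}\|\phi\|_{L^2}$. This proves \eqref{eq:t2}.

For \eqref{eq:t3}, let $\phi_M$ be the part of $\phi$ with $\scal n\sim M$. Let $L_M$ be the largest scale $L'\le L$ with $\sqrt p\,L'\le N^{-\eps}M$. If there is none, then $M\lessapprox1$, and we put $L_M=\frac12$. By \eqref{eq:t2}, the increments above $L_M$ contribute $\lessapprox M^{-1/2}\|\phi_M\|_{L^2}$. There are no such increments if $M>N^3$. For every $m$ we have
\begin{equation}\label{eq:smooth}
\sup_z\|\nabla_x^m\theta^k_{L'}(z)\|_p\le C_mN^3(\sqrt p\,L')^m.
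\end{equation}
Taking $m$ large in terms of $\eps$, we get $\|\scal{\theta^k_{L_M},\phi_M}\|_p\lessapprox M^{-1}\|\phi_M\|_{L^2}$. It remains to sum over dyadic $M$.
\end{proof}

\subsection{The second order object}

Let $H(t,x)$, $0\le t\le1$, be a kernel with
\[
\|H(t)\|_{L^1}\lesssim t,\qquad|\widehat H(t,n)|\le a_n,\qquad\sum_na_n^2\lessapprox1.
\]
Define $\cT(t)=\theta^k(t)\,(H(t)*\theta^l(0))$, $\cT_L=\E[\cT\,|\,\cG_L]$ and $\|\phi\|_a^2=\sum_na_n^2\|e^{in\cdot x}\phi\|^2_{L^2_tH_x^{-1/2}}$.

\begin{lem}\label{le:second}
We have $\displaystyle\int_0^1\|\scal{\cT_L-\cT_{L/2},\phi^r}\|_p\,{\rm d}r\lessapprox L^{-1/2}\|\phi\|_{L^2_{t,x}}+\|\phi\|_a$.
\end{lem}

\begin{proof}
Gaussian integration gives
\begin{equation}\label{eq:TL}
\cT_L(t)=\theta^k_L(t)\,\big((H+R_L)(t)*\theta^l_L(0)\big),\qquad R_L=H\,\big(e^{-kl\beta^2C_{>L}}-1\big).
\end{equation}
Let $\rho_L(t)=(Lt)^{-1/2}$ if $Lt\ge1$, and $\rho_L(t)=(L(t+J^{-1}))^{-1}$ if $Lt<1$. Then $\int_0^1\rho_L\lessapprox L^{-1/2}$. By \eqref{eq:tail}, we have $\|R_L(t)\|_{L^2}\lessapprox\rho_L(t)$ in the first case, and $L\|R_L(t)\|_{L^1}\lessapprox\rho_L(t)$ in the second. Let $\mathfrak m$ be the probability measure proportional to $|R_L(t)|^2$, respectively to $|R_L(t)|$. Using \eqref{eq:t1}, respectively $|\theta^{\pm1}_L|\lessapprox L$, we get for deterministic $g$
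\begin{equation}\label{eq:R}
\sup_{t',x}\Big\|\int R_L(t,y)\,g(y)\,\theta^{\pm1}_L(t',x+y)\,{\rm d}y\Big\|_p\lessapprox\rho_L(t)\|g\|_{L^2(\mathfrak m)}.
\end{equation}
The same holds with $x-y$ in place of $x+y$.

The derivative of $\cT_L$ in the direction $\psi'_L$ is $ik\beta\psi'_L\cT_L+il\beta\,\cU_L$, where
\[
\cU_L(t)=\theta^k_L(t)\,\big((H+R_L)(t)*(\theta^l_L\psi'_L)(0)\big).
\]
We iterate \eqref{eq:MP} four times as in \eqref{eq:iterate}, stopping whenever $\cU$ appears. With $L_1=L$, this bounds $\|\scal{\cT_L-\cT_{L/2},\phi}\|_p$ by the $L^p$ norms of
\[
{\rm(I)}\ \scal{\cT_{1/2},\pi_j\phi},\ 1\le j\le3,\qquad{\rm(II)}\ \scal{\cT_{L_4},\pi_4\phi},\qquad{\rm(III)}\ \scal{\cU_{L_j},\pi_{j-1}\phi},\ 1\le j\le4.
\]
Each term has a part with kernel $H$ and a part with kernel $R$. Below we apply Lemma~\ref{le:products} conditionally, followed by Minkowski's inequality.

\emph{The parts with kernel $H$.} By \eqref{eq:t1}, $\|H(t)*\theta^l_{L'}(0)\|_p\lessapprox1$ at each point. So by \eqref{eq:p1} and \eqref{eq:p2}, (I) and (II) are $\lessapprox L^{-1/2}\|\phi\|_{L^2}$. In (III) we apply \eqref{eq:p1} to $\psi'_{L_j}(0)$. The resulting factor $L_j^{-1}$ compensates $|\theta^l_{L_j}|$. By Plancherel's theorem and \eqref{eq:t3}, we are left with
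\[
\Big\|\Big(\sum_n\big|\scal{\theta^k_{L_j},\widehat H(\cdot,n)e^{in\cdot x}\pi_{j-1}\phi}\big|^2\Big)^{1/2}\Big\|_p\lessapprox\big\|\|\pi_{j-1}\phi\|_a\big\|_p.
\]
This equals $\|\phi\|_a$ for $j=1$. For $j\ge2$ it is $\lessapprox L^{-1/2}\|\phi\|_{L^2}$, by \eqref{eq:p3}.

\emph{The parts with kernel $R$.} These are estimated at each fixed $t$. By \eqref{eq:R}, both $R_{L'}(t)*\theta^l_{L'}(0)$ and $R_{L'}(t)*(\theta^l_{L'}\psi'_{L'})(0)$ have $L^p$ norm $\lessapprox\rho_{L'}(t)$ at each point. In (I), (II), and (III) with $j\ge2$, we apply \eqref{eq:p1} to the product $\pi$. This gives
\[
L^{-1}L'\rho_{L'}(t)\|\phi(t)\|_{L^2},\qquad\text{with }L'=\tfrac12,\ L_4,\ L_j\text{ respectively}.
\]
In (III) with $j=1$, we apply \eqref{eq:p1} to $\psi_L'(0)$, and then \eqref{eq:R}. We get
\[
\Big(\int\Big\|\int R_L(t,y)\,(\phi\theta^k_L)(t,x+y)\,{\rm d}y\Big\|_p^2{\rm d}x\Big)^{1/2}\lessapprox\rho_L(t)\|\phi(t)\|_{L^2},
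\]
which is the same bound with $L'=L$. Finally we replace $\phi$ by $\phi^r$ and integrate in $t$ and $r$. The result is $\lessapprox L^{-1}(L')^{1/2}\|\phi\|_{L^2}\le L^{-1/2}\|\phi\|_{L^2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:moments}(a)]
The first term is bounded by \eqref{eq:t3}. For the second, take $H=G_J$ and $a_n=C\scal n^{-1}\one_{|n|\le J}$. Since $\sum_{|n|\le J}\scal n^{-2}\scal{n+n'}^{-1}\lessapprox\scal{n'}^{-1}$, we have $\|\phi\|_a\lessapprox\|\phi\|_{L^2H^{-1/2}}$. By \eqref{eq:TL}, $\cT_{L'}$ satisfies \eqref{eq:smooth} with $N^3$ replaced by another fixed power of $N$. Also $\cT_{1/2}$ is constant in $x$, and $|\cT_{1/2}|\lessapprox\rho_{1/2}$. So the proof of \eqref{eq:t3} applies, with Lemma~\ref{le:second} in place of \eqref{eq:t2}.
\end{proof}

\subsection{The random matrix}

We use the iterated non-commutative Khintchine inequality (\cite{HP}, \cite[Section 9.8]{PisierOS}). Estimates of this type were brought to dispersive equations in \cite{DNY}. Let $(g^j_i)$ be independent standard Gaussians, and let $A_{i_1\dots i_m}$ be matrices. Then, in the Schatten norms with $p\ge2$,
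\begin{equation}\label{eq:NCK}
\Big\|\Big\|\sum g^1_{i_1}\cdots g^m_{i_m}A_{i_1\dots i_m}\Big\|_{\mathfrak S_p}\Big\|_p\le(C\sqrt p)^m\max_{S\subset\{1,\dots,m\}}\|A^S\|_{\mathfrak S_p}.
\end{equation}
Here $A^S$ is obtained by appending $(i_j)_{j\in S}$ to the row index and $(i_j)_{j\notin S}$ to the column index.

\begin{proof}[Proof of Lemma~\ref{le:moments}(b)]
We use \eqref{eq:iterate} with $m=5$, for the operator norm. The matrix associated with $\pi_j$, $0\le j\le4$, has norm $\lesssim\int_0^1\|\pi_j(t)\|_{L^\infty}{\rm d}t$. By Bernstein's inequality this is $\lessapprox1$ in $L^p$.

For the field $\theta^k_L\pi_5$, with $L=L_5$, we condition on $\theta^k_L$. We expand $\psi^j_{L_j}=\sum_ig_i^jf_i^j$ on $[0,1]\times\T^2$ and apply \eqref{eq:NCK}. Each $A^S$ has Hilbert--Schmidt norm at most $N^C$. Since $\|A^S\|_{\mathfrak S_p}\le\|A^S\|_{\rm op}^{1-2/p}\|A^S\|_{\mathfrak S_2}^{2/p}$, it suffices to show that $\|A^S\|_{\rm op}\lessapprox M^{1/2}$.

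Let $T_S:\ell^2\to L^2([0,1]\times\T^2)$ send the basis vector indexed by $(n,(i_j)_{j\in S})$ to $e_n\prod_{j\in S}f^j_{i_j}$. Define $T_{S^c}$ in the same way with $e'_n$. Then $\|A^S\|_{\rm op}\lessapprox L\|T_S\|\|T_{S^c}\|$. The operator $T_ST_S^*$ has convolution kernel $\Gamma_S\sum_{|n|\le M}e_n$, where $\Gamma_S=\prod_{j\in S}C_{L_j}$. Therefore
\[
\|T_S\|^2\lesssim\int_{-1}^1\min\big(\|\widehat{\Gamma_S}(t)\|_{\ell^1},\,M^2\|\widehat{\Gamma_S}(t)\|_{\ell^\infty}\big)\,{\rm d}t.
\]
Put $b=\min(1,M^2/L^2)$. By \eqref{eq:Gamma}, this is $\lessapprox1$ for $S=\emptyset$, $\lessapprox b$ for $|S|\ge1$, $\lessapprox L^{-1}$ for $|S|\ge3$, and $\lessapprox L^{-1}b$ for $|S|\ge4$. For every partition of five indices we get $\|T_S\|^2\|T_{S^c}\|^2\lessapprox L^{-1}b$. Hence $\|A^S\|_{\rm op}^2\lessapprox Lb\le M$.
\end{proof}

\subsection{Changing the truncation}

\begin{proof}[Proof of Lemma~\ref{le:moments}(c)]
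For $L\le N/2$, the field $\theta^k_L$ is the same for $J=N$ and $J=N'$. So the first bound follows from \eqref{eq:t2}.

For the second, take a dyadic $L\sim N^{1/40}$ and $M=L^4$. Split $G_J=\Pi_MG+H_J$, where $H_J=(1-\Pi_M)G_J$. Expand the contribution of $\Pi_MG$ to $Q_J^{k,l}$ in Fourier series, and use $\sum_{\zeta:|n|\le M}\varrho(\zeta)^{-1}\lesssim M^2$. By \eqref{eq:t3} and the first bound, its two values differ by $\lessapprox M^2N^{-1/2}$ in $L^p$.

Let $\widetilde Q_J$ be the contribution of $H_J$. By stationarity we may apply Lemma~\ref{le:second}, with $H=e^{-i\zeta_2\cdot z}H_J$ and $\phi=\one_{[0,\tau]}\phi_1\phi_2$. If $n_1$ is the spatial part of $\zeta_1$, then
\[
\|\phi\|_a^2\lesssim\sum_{|n|\ge M/2}\scal n^{-2}\scal{n+n_1}^{-1}\lesssim\scal{\zeta_1}M^{-1}.
\]
Hence $\|\widetilde Q_J-\E[\widetilde Q_J\,|\,\cG_L]\|_p\lessapprox\scal{\zeta_1}L^{-1/2}$. By \eqref{eq:TL},
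\[
\E[\widetilde Q_J\,|\,\cG_L]=\int_0^1\!\!\int_{\T^2}W_J(z)\,\Xi(z)\,{\rm d}z,\qquad W_J=H_J\,e^{-kl\beta^2C^J_{>L}},
\]
where $C^J_{>L}$ is the covariance for the truncation $J$, and
\[
\Xi(z)=\int(\one_{[0,\tau]}\phi_1\theta^k_L)(z'+z)\,(\one_{[0,\tau]}\phi_2\theta^l_L)(z')\,{\rm d}z'.
\]
The function $\Xi$ does not depend on $J$. It satisfies $|\Xi|\lessapprox L^2$ and $\|\Xi(z)-\Xi(0)\|_p\lessapprox\scal{\zeta_1}L^3|z|$. By \eqref{eq:tail}, the exponential in $W_J$ is $\lessapprox(t+J^{-1})^{-2}$, and it is bounded if $k=l$.

Consider first $t\ge1/M$. By \eqref{eq:G} and \eqref{eq:CL},
\[
\|H_{N'}(t)-H_N(t)\|_{L^1}\lesssim N^{-1/2},\qquad|C^{N'}_{>L}-C^N_{>L}|\lesssim(M/N)^{1/2}.
\]
So this region contributes $\lessapprox L^2M^3N^{-1/2}\lesssim L^{-1}$ to the difference.

Now consider $t\le1/M$. If $k=l$, this region contributes $\lessapprox L^2M^{-2}$. Let $k=-l$. Since $G(t)$ is supported in $|x|\le t$, we have $\int|H_J(t,x)||z|\,{\rm d}x\lesssim t/M$. Replacing $\Xi(z)$ by $\Xi(0)$ thus costs
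\[
\lessapprox\scal{\zeta_1}\frac{L^3}M\int_0^{1/M}\frac{t\,{\rm d}t}{(t+J^{-1})^2}\lessapprox\scal{\zeta_1}L^{-1}.
\]
Finally $\Xi(0)=|\theta^1_L|^2\int_0^\tau\!\int\phi_1\phi_2$, and $|\theta^1_L|$ is a deterministic constant. So what remains is the local term in $\mathcal E^{k,l}$, with
\begin{equation}\label{eq:c}
c_{N,N'}=|\theta^1_L|^2\int_0^{1/M}\!\!\int_{\T^2}\Big(H_{N'}e^{\beta^2C^{N'}_{>L}}-H_Ne^{\beta^2C^N_{>L}}\Big)\,{\rm d}z.
\end{equation}
This constant is $\lessapprox L^2$, and it does not depend on $\tau$, $k$, $\phi_1$ or $\phi_2$. As $L^{-1/2}\sim N^{-1/80}$, the proof is complete.
\end{proof}

\end{document}
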